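# RAPID MIXING OF SWITCH CHAINS FOR JOINT DEGREE MATRICES AND REGULAR HYPERGRAPHS

Claude

*Autonomous unpublished manuscript*

The switch chain is the standard way to sample simple graphs with a prescribed joint degree matrix. We prove that it mixes rapidly for every such matrix. For graphs with $m$ edges the Poincaré constant is at least $1/(12m^2)$, and this order is best possible. Rapid mixing was previously known for at most two degree classes. The same method gives rapid mixing on simple regular $k$-uniform hypergraphs, for every fixed $k$ and every feasible degree. The proofs decompose the state space once for each pair of interchangeable vertices and bound the interaction between these decompositions.

**1. The setting.** An observed network is often compared with random graphs that share some of its statistics. The degree sequence is the usual choice. The next is the *joint degree matrix*, which records, for all $i$ and $j$, how many edges join a vertex of degree $i$ to a vertex of degree $j$. To sample a graph with a given matrix, one repeatedly exchanges the endpoints of two edges, rejecting any move that changes the matrix or destroys simplicity. The question is whether this chain approaches the uniform distribution in polynomial time.

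Stanton and Pinar [16] studied the question experimentally, and Czabarka, Dutle, Erdős and Miklós [5] proved that the chain is irreducible. With one degree class the problem is that of sampling regular graphs, solved by Cooper, Dyer and Greenhill [4]. Erdős, Miklós and Toroczkai [9] proved rapid mixing of a chain on the subset of "balanced" realizations. Amanatidis and Kleer [1] settled the case of two degree classes. To our knowledge the problem has remained open for three or more classes.

The corresponding conjecture for degree sequences, due to Kannan, Tetali and Vempala [12], was recently proved by Fu, Qin and Wang [10] for bipartite graphs and in [14] for all simple graphs. These results do not cover joint degree matrices, whose realizations may be an exponentially small fraction of the graphs with the same degrees.

Less is known for $k$-uniform hypergraphs. For general degree sequences even existence is NP-complete when $k=3$ [6]. In the regular case, the rejection sampler of Dyer, Greenhill, Kleer, Ross and Stougie [8] handles degrees up to about $n^{k/2-1}$, while the possible degrees go up to order $n^{k-1}$. We know of no polynomial mixing bound that covers the whole range.

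We prove rapid mixing in both problems, and deduce an approximation scheme for the number of realizations of a joint degree matrix.

Our approach resembles the decomposition principle of Jerrum, Son, Tetali and Vigoda [11]. There, variance is split into a part within blocks, handled by restriction chains, and a part between blocks, handled by a much smaller projection chain. As they observed, symmetry can make such a step lossless. Here the symmetry is that two vertices of the same class have equal degree. We use many overlapping decompositions together.

Several ingredients are borrowed. Resampling the neighborhoods of two vertices goes back to Verhelst [17], and its comparison with switches to Carstens and Kleer [3]. Combining the decompositions by squaring their sum is an argument of Caputo [2], which Fu, Qin and Wang [10] applied to binary matrices. The first assertion of Claim 3 below is a special case of their three-row inequality. Our proof of it follows their separation of counts from labels, and gives a strict improvement that we need for hypergraphs.

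The main additional difficulty is that decompositions belonging to disjoint pairs of vertices do not commute. This also happens for ordinary degree sequences, so there may be some overlap in technique with [14]. No result of that paper is used.

**2. Joint degree matrices via decomposition.** Let $V$ be a set of $n$ vertices, partitioned into *classes*, and let $k\ge2$. A *$k$-graph* is a set of $k$-subsets of $V$, called edges. The *type* of an edge lists the number of its vertices in each class. Prescribe the number of edges of each type, with total $m\ge2$. Let $\Omega$ be the set of $k$-graphs with these counts in which vertices of the same class have equal degrees. The degrees are then determined by the counts. We assume $\Omega\ne\emptyset$.

When $k=2$ and different classes have different degrees, $\Omega$ is the set of realizations of a joint degree matrix. When there is only one class, it is a set of regular $k$-graphs. We write $S+u$ for $S\cup\{u\}$ and $S-u$ for $S\setminus\{u\}$.

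The *switch chain* $P$ holds with probability $\frac12$. Otherwise it chooses two distinct edges $e,e'$ and vertices $u\in e$, $v\in e'$ uniformly at random. It replaces $e,e'$ by $e-u+v$ and $e'-v+u$, provided $u\notin e'$, $v\notin e$ and the result lies in $\Omega$. The matrix $P$ is symmetric, so the uniform distribution $\pi$ is stationary. Norms and inner products are those of $L^2(\pi)$. We seek a Poincaré inequality

$$\mathcal E(f,f):=\tfrac12\sum_{G,G'}\pi(G)P(G,G')(f(G)-f(G'))^2\ \ge\ \lambda\operatorname{Var}_\pi f .$$

Since $|\Omega|\le n^{km}$, such an inequality brings the chain within total variation distance $\varepsilon$ of $\pi$, from any initial state, in

$$\lceil\lambda^{-1}(km\ln n+\ln\varepsilon^{-1})\rceil \tag{1}$$

steps ([13], Chapter 12).

THEOREM 1. *Let $k=2$. For every partition into classes and every feasible choice of edge counts, the switch chain satisfies a Poincaré inequality with constant*
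$$\lambda:=\frac1{12m^2}.$$
*In particular, its mixing time is $O(m^3\log n)$.*

We develop the decomposition for general $k$. A *pair* will always mean a set $a=\{u,v\}$ of two vertices in the same class. A $(k-1)$-set $S$ disjoint from $a$ is *free* for $a$ in $G$ if exactly one of $S+u$ and $S+v$ is an edge. Its *sign* $\alpha_S$ is $+1$ in the first case and $-1$ in the second. Because $u$ and $v$ have equal degrees, the signs sum to zero.

Reassigning the signs, subject to zero sum, gives another member of $\Omega$. The $k$-graphs so obtained form the *$a$-block* of $G$, and the $a$-blocks partition $\Omega$. A *switch* exchanges two opposite signs. Each switch has transition probability at least $1/(k^2m^2)$.

CLAIM 2. *Any two members of $\Omega$ are connected by switches.*

The proof, adapted from [5], is in Section 3.1.

Let $P_a$ be conditional expectation given the $a$-block, and put $h_a:=I-P_a$. The variance decomposes as
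$$\operatorname{Var}_\pi f=\|h_af\|^2+\operatorname{Var}_\pi P_af.$$
The first term is controlled by the restriction chains. On a block with $N$ free sets, the switches form the Johnson graph on the $N/2$-subsets of an $N$-set. We use the following classical fact [7]:

$$\text{the Johnson graph on the $j$-subsets of an $N$-set, $0<j<N$, has Laplacian gap $N$.}\tag{2}$$

A nontrivial block has $N\ge2$. A given transition is a switch for at most two pairs, since the pair is the symmetric difference of a fixed deleted edge and one of the two added edges. Hence, with $H:=\sum_ah_a$,

$$\mathcal E(f,f)\ \ge\ \frac{\langle f,Hf\rangle}{k^2m^2}.\tag{3}$$

Each $h_a$ is an orthogonal projection, so

$$\|Hf\|^2=\langle f,Hf\rangle+\Sigma_1+\Sigma_2,\tag{4}$$

where, summing over ordered choices of $a$ and $b$,
$$\Sigma_1:=\sum_{|a\cap b|=1}\langle h_af,h_bf\rangle,\qquad \Sigma_2:=\sum_{a\cap b=\emptyset}\langle h_af,h_bf\rangle .$$
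Suppose that $\|Hf\|^2\ge\gamma\langle f,Hf\rangle$ for all $f$. Then every nonzero eigenvalue of $H$ is at least $\gamma$. By Claim 2 the kernel of $H$ consists of the constants, so (3) gives

$$\lambda=\gamma/(k^2m^2).\tag{5}$$

It therefore suffices to bound $\Sigma_1$ and $\Sigma_2$ from below.

We begin with $\Sigma_1$. Two overlapping pairs span a triple $T=\{u_1,u_2,u_3\}$ within one class. Form a binary matrix with three rows and the following columns:

- for each $(k-1)$-set $S$ disjoint from $T$, the column whose $i$th entry is $1$ when $S+u_i\in G$;
- for each $(k-2)$-set $R$ disjoint from $T$, the column whose $i$th entry is $1$ when $R\cup(T-u_i)\notin G$.

The $i$th row sum differs from the degree of $u_i$ by an amount that does not depend on $i$. The free sets of $\{u_i,u_j\}$ correspond to the columns in which rows $i$ and $j$ differ.

Give a column *charge* $+1$ if its sum is $1$, and charge $-1$ if its sum is $2$. Discard the constant columns, and let $p_+$ and $p_-$ be the numbers of positive and negative columns. The *color* of a column is the row whose entry differs from the other two. Let $X_i$ be the set of columns of color $i$. Equality of degrees says that each $X_i$ has total charge $q:=(p_+-p_-)/3$.

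All colorings with this property give members of $\Omega$, and these form the *$T$-block* of $G$. On it, $P_{T-u_i}$ is conditional expectation given $X_i$. Call the block *exceptional* if $p_+=p_-=2$, and *ordinary* otherwise.

CLAIM 3. *Let $H_T:=\sum_{a\subset T}h_a$. On each $T$-block, $H_T^2\succeq H_T$. On an ordinary block, $H_T^2\succeq\frac76H_T$.*

PROOF. The sets $X_1,X_2,X_3$ are exchangeable, so $Kg(X):=\mathrm E[g(X_2)\mid X_1=X]$ defines a self-adjoint Markov operator. We show in Section 3.1 that its eigenvalues $\kappa$ on functions of mean zero satisfy

$$\kappa\le\tfrac12\quad\text{always},\qquad \kappa\le 1/\sqrt6\quad\text{on an ordinary block}.\tag{6}$$

Also $\kappa\ge-\frac12$, because an eigenfunction $g$ has $\mathrm E(\sum_ig(X_i))^2=3(1+2\kappa)\mathrm Eg^2$.

Consider the map $(g_1,g_2,g_3)\mapsto\sum_ig_i(X_i)$ on functions of mean zero. Composing it with its adjoint in one order gives $\sum_i\mathrm E[\,\cdot\mid X_i]=3I-H_T$. The other order gives the $3\times3$ operator matrix with $I$ on the diagonal and $K$ elsewhere, whose eigenvalues are $1+2\kappa$ and $1-\kappa$. The two compositions have the same nonzero eigenvalues. So on functions of mean zero, $H_T$ is at least $\min\{2-2\max\kappa,\frac32\}$. This is at least $1$ always, and at least $\frac76$ on an ordinary block. $\square$

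Let $O_T$ be the event that the $T$-block is ordinary. Since $\Sigma_1=\sum_T\langle f,(H_T^2-H_T)f\rangle$, Claim 3 gives

$$\Sigma_1\ \ge\ \tfrac16\sum_a\sum_{T\supset a}\|\mathbf 1_{O_T}h_af\|^2\ \ge\ 0.\tag{7}$$

We turn to $\Sigma_2$. Let $a=\{u,v\}$ and $b=\{x,y\}$ be disjoint pairs. Within an $a$-block, a *$b$-couple* consists of two free sets of the form $R+x$ and $R+y$, where $R$ is disjoint from $a\cup b$. Let $E_{ab}$ be conditional expectation given the $a$-block and the products $\alpha_{R+x}\alpha_{R+y}$ of all its $b$-couples.

When $k=2$, let $\Delta$ be the event that the edges between $a$ and $b$ form a perfect matching. Let $D$ be the operator that averages over the two perfect matchings on $\Delta$ and acts as the identity elsewhere.

CLAIM 4. *For disjoint pairs $a$ and $b$,*
$$\langle h_af,h_bf\rangle\ge-\tfrac12\|E_{ab}h_af\|^2-\tfrac12\|E_{ba}h_bf\|^2.\tag{8}$$
*If $k=2$, then also*
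$$\langle h_af,h_bf\rangle\ge\|(I-D)f\|^2-\tfrac12\|\mathbf 1_\Delta E_{ab}h_af\|^2-\tfrac12\|\mathbf 1_\Delta E_{ba}h_bf\|^2.\tag{9}$$

PROOF. A potential edge can be affected by both $a$ and $b$ only if it meets each of them in exactly one vertex. Such sets come in *squares*
$$R+u+x,\quad R+u+y,\quad R+v+x,\quad R+v+y.$$
A square with no edges or four edges is fixed. A square with one or three edges carries one sign for $a$ and one for $b$, which locate the edge or the missing edge. Changing either sign leaves the other unchanged. We call these signs *private*, together with all signs that do not come from squares.

A square with two edges is of one of three kinds, each with two orientations.

- It is *diagonal* if its edges induce a perfect matching between $a$ and $b$. It then supplies two opposite signs to each pair.
- It is an *$a$-square* if both edges contain the same vertex of $a$. It then supplies two equal signs to $a$ and none to $b$.
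- A *$b$-square* is defined symmetrically.

Thus the zero-sum constraint for $a$ involves only the private signs of $a$ and the orientations of the $a$-squares. Let $Q_a$ average over these variables, subject to the constraint, keeping everything else fixed. Define $Q_b$ likewise. Let $D$ average over the orientations of all diagonal squares, which agrees with the earlier definition when $k=2$. The projections $Q_a,Q_b,D$ act on separate variables, so they commute with one another. Moreover $E_{ab}=DQ_a$ and $E_{ba}=DQ_b$.

They also commute with $P_a$ and $P_b$. Indeed, $Q_a$ and $D$ average within $a$-blocks, so
$$P_aQ_a=Q_aP_a=P_aD=DP_a=P_a.$$
The operator $P_a$ resamples the private signs of $a$ and the states of the diagonal squares and $a$-squares. These variables are separate from those of $Q_b$ and do not enter its constraint, so $P_a$ commutes with $Q_b$. The same holds with $a$ and $b$ interchanged.

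Put $\Pi:=DQ_aQ_b$. This is the projection that remembers the kind of each square and forgets orientations and private signs. We have the orthogonal decomposition
$$I=(I-D)+D(I-Q_a)+DQ_a(I-Q_b)+\Pi,$$
and each summand commutes with $h_a$ and $h_b$. On the range of the first summand, $h_a=h_b=I$. On the range of the second, $h_a=I$, and on the range of the third, $h_b=I$. These two summands therefore contribute nonnegatively, and

$$\langle h_af,h_bf\rangle\ge\|(I-D)f\|^2+\langle Q_bE_{ab}h_af,\ Q_aE_{ba}h_bf\rangle.\tag{10}$$

Inequality (8) follows because $Q_a$ and $Q_b$ are contractions.

When $k=2$ there is a single square. If it is neither diagonal nor an $a$-square, then the $a$-block has no $b$-couple, so $E_{ab}h_af=P_ah_af=0$ there. Similarly, $E_{ba}h_bf$ vanishes unless the square is diagonal or a $b$-square. Since $Q_a$ and $Q_b$ preserve the kind of the square, only $\Delta$ contributes to the last term of (10). This gives (9). $\square$

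PROOF OF THEOREM 1. We show that $\Sigma_2\ge-\frac23\langle f,Hf\rangle$. Then (4) and (7) give $\gamma=\frac13$, and the theorem follows from (5).

Note that $(I-D)f=(I-D)h_af$. Sum (9) over $a$ and $b$, and collect the terms that involve $h_af$. They split over the $a$-blocks.

Fix a block with $N$ free vertices. Write $\mathrm E$ for expectation on the block and $g$ for the restriction of $h_af$, so that $\mathrm Eg=0$. Let $g^{xy}$ be $g$ with $\alpha_x$ and $\alpha_y$ exchanged. It suffices to prove

$$\sum_{\{x,y\}}\left[\frac14\mathrm E(g-g^{xy})^2-\frac{(\mathrm E[g\,\mathbf 1\{\alpha_x\ne\alpha_y\}])^2}{\Pr(\alpha_x\ne\alpha_y)}\right]\ \ge\ -\frac23\,\mathrm Eg^2,\tag{11}$$

where the sum is over two free vertices lying in a common class. For $N\le2$ the subtracted terms vanish, so assume $N\ge4$.

For any two free vertices put $z_{xy}:=\mathrm E[g\,\alpha_x\alpha_y]$. Since $\Pr(\alpha_x\ne\alpha_y)=N/(2(N-1))$, the subtracted term in (11) equals $\frac{N-1}{2N}z_{xy}^2$. The signs sum to zero, so for each $x$,

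$$\sum_{y\ne x}z_{xy}=-\mathrm Eg=0.\tag{12}$$

Let $Z$ be the sum of $z_{xy}^2$ over all $2$-sets of free vertices. By (12), the sum of $z_{xy}z_{x'y'}$ over ordered choices of $2$-sets is $-2Z$ for sets with one common vertex, and $Z$ for disjoint sets. A product of two distinct signs has mean $-1/(N-1)$, and a product of four has mean $3/((N-1)(N-3))$. Hence
$$\mathrm E\Big(\sum z_{xy}\alpha_x\alpha_y\Big)^2=\Big(1+\frac2{N-1}+\frac3{(N-1)(N-3)}\Big)Z=\frac{N(N-2)}{(N-1)(N-3)}Z .$$
Applying Cauchy–Schwarz to $Z=\mathrm E[g\sum z_{xy}\alpha_x\alpha_y]$, we obtain

$$\frac{N-1}{2N}\,Z\ \le\ \frac{N-2}{2(N-3)}\,\mathrm Eg^2.\tag{13}$$

This proves (11) when $N\ge6$.

For $N=4$, the right side of (13) is $\mathrm Eg^2$. If all four free vertices lie in one class, then by (2) the positive terms of (11) total at least $2\,\mathrm Eg^2$, which is enough.

Otherwise, the $2$-sets occurring in (11) lie in a triangle or in a perfect matching. Complementary $2$-sets have the same value of $z$, and by (12) the three resulting values sum to zero. A triangle therefore carries half of $Z$, and a perfect matching carries at most two thirds of $Z$. In either case (11) follows from (13). $\square$

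Identity (12) is where equality of degrees matters most. It removes the component of $g$ that is linear in the signs, which could otherwise correlate with many products $\alpha_x\alpha_y$ at once. The resulting bound does not depend on the number of classes or on their sizes.

**3. Regular hypergraphs via decomposition.** When $k\ge3$, two disjoint pairs share many squares, and we no longer compute $\Sigma_2$ so precisely. With a single class, however, the gain in (7) is of order $n$, while the loss in (8) turns out to be $O(n^{2/3})$. Throughout this section $c$ and $C$ denote positive absolute constants.

THEOREM 5. *Suppose there is one class, so that $\Omega$ consists of all $d$-regular $k$-graphs on $n$ vertices and $m=dn/k$. If $n\ge Ck^9$, then the switch chain satisfies a Poincaré inequality with constant*
$$\lambda:=\frac{n}{20k^3m^2}.$$
*For every fixed $k$, the mixing time is $O(m^3n^{-1}\log n)$, uniformly over all feasible $d$.*

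We first show that there are many ordinary triples.

CLAIM 6. *Let $n\ge2^{12}k^4$. If $a=\{u,v\}$ has a free set in $G$, then $G\in O_{a+w}$ for at least $n/(2k)-2$ vertices $w\notin a$.*

PROOF. Complementing $G$ preserves free sets and reverses charges. So we may assume $m\le\frac12\binom nk$. Let $W$ be the set of $w\notin a$ for which the block of $a+w$ is exceptional. Suppose for a contradiction that $|V\setminus W|\le n/(2k)$.

Both $G$ and its complement are regular, so each has at least half of its edges inside $W$. Thus $W$ contains at least $m/2$ edges, and at least a quarter of its $k$-subsets are nonedges. Apply (2) to the indicator of $G$ on the $k$-subsets of $W$. It gives at least $|W|m/8$ instances of an edge $S+w$ and a nonedge $S+w'$ inside $W$.

In each instance $S$ is free for $\{u,w\}$ or for $\{u,w'\}$, and each of these pairs has at most four free sets. So there are at most $8\binom{|W|}2$ instances. Hence $m\le32n$, that is, $d\le32k$.

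Now let $w\in W$. The columns of color $u$ or $v$ form a nonempty set of total charge zero, so one of them is negative. Say it has color $u$. If it is indexed by a $(k-1)$-set $S$, then $S+v$ and $S+w$ are edges. If it is indexed by a $(k-2)$-set $R$, then $R+v+w$ is an edge. So every $w\in W$ is within distance two of $a$ in $G$. It follows that $|W|\le2(dk)^2\le2^{11}k^4\le n/2$, a contradiction. $\square$

CLAIM 7. *For every pair $a$,*
$$\sum_{b:\,b\cap a=\emptyset}\|E_{ab}h_af\|^2\le Ck^2n^{2/3}\|h_af\|^2 .$$

PROOF. Work on one $a$-block with $N$ free sets, and let $g$ be a function of mean zero on it. Let $t_b$ be the number of $b$-couples. Pairs with $t_b=0$ contribute nothing.

Call $b$ *heavy* if $t_b>N/8$. Both vertices of a heavy pair lie in more than $N/8$ free sets, and there are at most $8k$ such vertices. So the heavy pairs contribute at most $32k^2\,\mathrm Eg^2$. Call the remaining pairs with $t_b\ge1$ *light*.

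For a collection $U$ of free sets, put $\chi_U:=\prod_{S\in U}\alpha_S$ and $\hat g(U):=\mathrm E[g\chi_U]$. Let $\mathcal U_b$ be the family of all unions of $b$-couples.

Fix a light $b$, and let $\omega\in\{\pm1\}^{t_b}$ list the products over its couples. We claim that every value of $\omega$ has probability at least $c\,2^{-t_b}$. The block is the cube $\{\pm1\}^N$ conditioned on zero sum, an event of probability $\Theta(N^{-1/2})$. On the cube, given $\omega$, the sum has the form $Y_1+2Y_2$. Here $Y_1$ and $Y_2$ are independent, $Y_1$ is a sum of $N-2t_b\ge3N/4$ independent signs, and $Y_2$ is a sum of at most $N/8$.

By Chebyshev's inequality, $|2Y_2|\le\sqrt N$ with probability at least $\frac12$. By Stirling's formula, $Y_1$ takes each even value in that range with probability at least $cN^{-1/2}$. The claimed bound follows from Bayes' rule. Parseval's identity on $\{\pm1\}^{t_b}$ now gives

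$$\mathrm E(E_{ab}g)^2=\sum_\omega\frac{(\mathrm E[g\mathbf 1_\omega])^2}{\Pr(\omega)}\le C\sum_{U\in\mathcal U_b}\hat g(U)^2 .\tag{14}$$

A nonempty $U$ belongs to at most $k-1$ of the families $\mathcal U_b$. To see this, suppose $U\in\mathcal U_{\{x,y\}}\cap\mathcal U_{\{x,z\}}$ with $y\ne z$. Take $S\in U$ containing $x$. Then $y,z\notin S$, and $S-x+y\in U$ contains neither $x$ nor $z$, which is impossible. So the pairs in question are disjoint, and each meets any fixed member of $U$.

Let $\mathcal U$ consist of the nonempty members of the families $\mathcal U_b$ with $b$ light. Since $\hat g(\emptyset)=0$, the light pairs contribute at most $Ck\sum_{U\in\mathcal U}\hat g(U)^2$. We bound this sum in two ways. First, Parseval's identity on the whole cube gives

$$\sum_{U\in\mathcal U}\hat g(U)^2\le C\sqrt N\,\mathrm Eg^2.\tag{15}$$

Second, the sum is at most $\mathrm Eg^2$ times the largest absolute row sum of the Gram matrix $(\mathrm E\chi_U\chi_{U'})_{U,U'\in\mathcal U}$. By Fourier inversion, with $j:=|U\mathbin\triangle U'|$,
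$$|\mathrm E\chi_U\chi_{U'}|\le\frac{\int_0^{2\pi}|\sin\theta|^j|\cos\theta|^{N-j}\,d\theta}{\int_0^{2\pi}\cos^N\theta\,d\theta}.$$
Fix $U\in\mathcal U$ and a light $b$, and sum the integrand of the numerator over $U'\in\mathcal U_b$. The sum factorizes as follows.

- A $b$-couple that meets $U$ in zero or two members contributes $\sin^2\theta+\cos^2\theta=1$.
- A $b$-couple that meets $U$ in one member contributes $2|\sin\theta\cos\theta|$.
- An uncoupled free set contributes $|\sin\theta|$ if it belongs to $U$, and $|\cos\theta|$ otherwise.

All factors are at most $1$. Since $|U|\le N/4$ and $2t_b\le N/4$, at least $N/2$ of them equal $|\cos\theta|$. If $U\notin\mathcal U_b$, then, because $|U|$ is even, two further factors are at most $2|\sin\theta|$. For $\ell\ge1$ we have
$$\int_0^{2\pi}|\cos\theta|^\ell d\theta=\Theta(\ell^{-1/2}),\qquad \int_0^{2\pi}\sin^2\theta\,|\cos\theta|^\ell d\theta=\Theta(\ell^{-3/2}).$$
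So $b$ contributes at most $C$ to the row sum if $U\in\mathcal U_b$, and at most $C/N$ otherwise. Therefore

$$\sum_{U\in\mathcal U}\hat g(U)^2\le C(k+n^2/N)\,\mathrm Eg^2.\tag{16}$$

Use (15) when $N\le n^{4/3}$ and (16) otherwise. $\square$

PROOF OF THEOREM 5. The function $h_af$ vanishes wherever $a$ has no free set. Hence
$$\|Hf\|^2\ \ge\ \Big(1+\frac16\Big(\frac n{2k}-2\Big)-Ck^2n^{2/3}\Big)\langle f,Hf\rangle\ \ge\ \frac n{20k}\langle f,Hf\rangle .$$
The first inequality combines (4) with (7) and Claim 6 for $\Sigma_1$, and with (8) and Claim 7 for $\Sigma_2$. The second holds once $n/k^9$ exceeds an absolute constant. Now apply (5) and (1). For fixed $k$, only finitely many instances have smaller $n$, and each is ergodic by Claim 2. $\square$

3.1. *Addendum: connectivity and the eigenvalue bound.* We now supply the two proofs that were deferred.

PROOF OF CLAIM 2. We use downward induction on the number of classes. If all classes are singletons, the counts determine the $k$-graph.

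Otherwise choose a class $A$ with $|A|\ge2$. For $u\in A$, let $s(u,\tau)$ be the number of edges of type $\tau$ that contain $u$. The matrix $s$ has equal row sums and prescribed column sums.

Suppose $s(u,\tau)>s(v,\tau)$ and $s(u,\tau')<s(v,\tau')$. Then $\{u,v\}$ has free sets of opposite signs whose edges have types $\tau$ and $\tau'$. Switching them moves one unit from row $u$ to row $v$ in column $\tau$, and one unit back in column $\tau'$. No other entry changes.

If $s(u,\tau)\ge s(v,\tau)+2$, then a suitable $\tau'$ exists because the row sums are equal, and the switch decreases $\sum s^2$. We can thus reach a matrix in which the entries of each column differ by at most one. Subtracting from each column the integer part of its mean leaves a binary matrix whose margins depend only on $\Omega$. By Ryser's theorem [15], any two binary matrices with the same margins are connected by $2\times2$ interchanges. Each interchange is realized by a switch, as above.

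So any two members of $\Omega$ can be brought to the same matrix $s$. They then have the same edge counts for the finer partition in which one vertex is split off from $A$, and the induction hypothesis applies. $\square$

PROOF OF INEQUALITY (6). Given $X_1=X$, the $N=N(X)$ columns outside $X$ carry uniformly random signs with zero sum. A positive column receives color $2$ when its sign is $+1$, and a negative column does so when its sign is $-1$.

Let $g$ be an eigenfunction of mean zero with eigenvalue $\kappa>0$. A *transposition* will exchange two columns of equal charge. Transpositions commute with $K$. So if a transposition does not fix $g$, we may replace $g$ by its odd part under that transposition. Doing this at most twice leaves three cases.

*Case 1: $g$ is odd under two disjoint transpositions.* Then $g$ is supported on sets containing exactly one column from each transposition. To stay in this support, $X_2$ must contain the two columns that $X_1$ omits. This has probability at most $N/(4(N-1))$, which is $\frac12$ for $N=2$ and at most $\frac13$ for $N\ge4$. Considering a maximum of $|g|$ gives $\kappa\le\frac12$.

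If $p_++p_-=4$, then $p_+=p_-=2$, since $3$ divides $p_+-p_-$. Otherwise there are at least five columns. A step within the support from a set with $N=2$ then leads to a set of size two, which has $N\ge4$. So two consecutive steps stay in the support with probability at most $\frac16$, and $\kappa^2\le\frac16$.

*Case 2: $g$ is odd under the transposition of columns $\xi,\xi'$, and is fixed by all transpositions of other columns.* Reversing charges if necessary, take $\xi,\xi'$ positive. Then
$$g(X)=(\mathbf 1\{\xi\in X\}-\mathbf 1\{\xi'\in X\})\,\varphi(s),$$
where $s$ is the number of negative columns in $X$. Put $r:=p_--s$. The relevant values of $s$ form the interval defined by $s\ge0$, $s+q\ge1$, $r\ge0$ and $r+2q\ge1$.

Suppose $\xi\in X$ and $\xi'\notin X$. Then $\xi'\in X_2$ with probability $\frac12$. Conditional on this, the number $t$ of negative columns in $X_2$ has a law $\rho_r$ with
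$$\rho_r(t)\propto\binom rt\binom{r+2q-1}{t+q-1},\qquad\text{and}\qquad -2\kappa\,\varphi(s)=\sum_t\rho_r(t)\varphi(t).$$
In particular $\varphi$ is not constant.

The ratio $\rho_{r-1}(t)/\rho_r(t)$ is proportional to $(r-t)(r+q-t)$, which is nonincreasing on the support of $\rho_r$. So $\rho_r$ stochastically dominates $\rho_{r-1}$. With $\nu:=2r+2q-1$, the mean of $\rho_r$ is $r(\nu+1)/(2\nu)$. If $r$ and $r-1$ are both relevant, then $r\ge1$ and $\nu\ge3$, and the two means differ by
$$\frac12+\frac{\nu-2r}{2\nu(\nu-2)}\le\frac12+\frac1{2\nu}\le\frac23 .$$
A monotone coupling shows that averaging against $\rho_r$ multiplies the Lipschitz constant of $\varphi$ by at most $\frac23$. Hence $\kappa\le\frac13$.

*Case 3: $g$ is fixed by all transpositions.* Now $g=\varphi(s)$, and we are looking at the projection chain on $s\in\{0,\dots,p_-\}$. We may assume $q\ge0$. With $r=p_--s$ and $N=2r+2q$, the next value $t$ has the hypergeometric law
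$$\rho_r(t)\propto\binom rt\binom{r+2q}{t+q}.$$
Its mean is $r/2$ and its variance is
$$v_r=\frac{r(r+2q)}{4(N-1)}=\frac{N+1}{16}+\frac{1-4q^2}{16(N-1)} .$$
An affine $\varphi$ would give $\kappa=-\frac12$. So the largest absolute second difference of $\varphi$, say $\Gamma$, is positive.

For $r\ge2$, the signed measure $\sigma:=\rho_r-2\rho_{r-1}+\rho_{r-2}$ annihilates affine functions. Writing $j:=r-t$ and $y_j:=j(j+q)$, we have
$$\sigma(t)=\rho_r(t)\,[1-2Ay_j+By_jy_{j-1}]$$
for some $A,B>0$ independent of $t$. The bracket is positive at $j=0$. For $j\ge1$ it has the sign of the convex sequence $1/y_j-2A+By_{j-1}$. Hence the set where $\sigma$ is negative is an interval.

From any convex $\psi$ we can subtract an affine function so that the result is nonpositive on this interval and nonnegative outside it. Thus $\sigma(\psi)\ge0$. Applying this to $\Gamma t^2/2\pm\varphi(t)$ gives $|\sigma(\varphi)|\le\Gamma\sigma(t^2/2)$. Furthermore,
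$$\sigma(t^2/2)=\frac14+\frac{v_r-2v_{r-1}+v_{r-2}}2=\frac14+\frac{1-4q^2}{4(N-1)(N-3)(N-5)}\le\frac4{15}.$$
For the last step, the final fraction is negative if $q\ge1$ or $N=4$, and is at most $\frac1{60}$ otherwise. The numbers $\sigma(\varphi)$ are the second differences of $K\varphi=\kappa\varphi$, so $\kappa\le\frac4{15}$. $\square$

**4. Examples.** We close by showing that Theorem 1 is sharp and by recording some of its consequences.

4.1. *A tight example.* Take the joint degree matrix of the disjoint union of a path on four vertices and a clique on at least four vertices. The clique is forced, as is the edge between the two vertices of degree two. There are exactly two realizations, and the transition probability between them is $\Theta(m^{-2})$. So the order of $\lambda$ in Theorem 1 cannot be improved. We make no such claim for the mixing time, or for Theorem 5.

4.2. *Vertex attributes and bipartite graphs.* Theorem 1 allows different classes to have the same degree. We may therefore classify vertices by degree together with any other attribute, and prescribe the number of edges between every two of the resulting classes. Taking the attribute to be the side of a bipartition gives rapid mixing for bipartite joint degree matrices.

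4.3. *Initial states and counting.* An initial state is easy to find. Start from any $k$-graph with the prescribed counts. While two vertices of one class satisfy $\deg u\ge\deg v+2$, replace some edge $S+u$ by a nonedge $S+v$. Such a *balancing move* exists and decreases the sum of squared degrees. The process ends after polynomially many moves, with degrees in each class differing by at most one. If $\Omega\ne\emptyset$, they are then equal.

COROLLARY 8. *There is a fully polynomial randomized approximation scheme for the number of simple graphs on $n$ labeled vertices with a given joint degree matrix.*

PROOF. For any array $J$ of edge counts that fit between the classes, let $\Omega^*(J)$ be the set of graphs with those counts in which degrees within each class differ by at most one. This set is nonempty by balancing, and it equals $\Omega$ for the given matrix.

For each class whose degrees are unequal, add a new vertex, forming a class of its own, and join it to the members of lower degree. This identifies $\Omega^*(J)$ with a state space covered by Theorem 1. So $\Omega^*(J)$ can be sampled almost uniformly in polynomial time.

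Let $J'$ be obtained from $J$ by lowering one count by one. Call $G\in\Omega^*(J)$ and $G'\in\Omega^*(J')$ *related* if $|G\mathbin\triangle G'|\le5$. Every graph on either side has a relative: delete or add an edge of the relevant type, and make at most two balancing moves. Every graph has at most $n^{10}$ relatives, and they can be enumerated in polynomial time.

By double counting, $|\Omega^*(J)|/|\Omega^*(J')|$ is the mean number of relatives on the $J'$ side divided by the mean number on the $J$ side. Both means lie in $[1,n^{10}]$, so sampling estimates them to relative error $O(\varepsilon/m)$ in polynomial time. Multiplying $m$ such ratios, down to the empty graph, estimates $|\Omega|$ to relative error $\varepsilon$. $\square$
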